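# Galois representations in the $p$-adic étale cohomology of the Drinfeld tower in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $p$-adic étale cohomology of the Drinfeld tower for ${\rm GL}_n(F)$ contains every potentially diagonalizable de Rham representation of dimension $n$ with weights $0,\dots,n-1$ and irreducible Weil–Deligne representation. Here $F$ is any finite extension of $\mathbf Q_p$, and $p$ is large with respect to $n$. The de Rham periods of the embedding are nonzero, and they lie in the part of the cohomology prescribed by the classical Langlands correspondence. For $n=3$ the diagonalizability condition is automatic. The key step is a lower bound for the local periods of a primitive integral class on a compact quotient of the tower, which is uniform in the quotient.

## 1. Introduction

Let $F$ be a finite extension of $\mathbf Q_p$ and let $C$ be a completed algebraic closure of $F$. Write $\mathcal G_F\supset W_F\supset I_F$ for the Galois, Weil and inertia groups. Fix $n\ge 2$, and set $d=n-1$ and $G={\rm GL}_n(F)$. Let $(\breve{\mathcal M}_m)_{m\geq 0}$ be the Drinfeld tower for $G$. Its members are Stein spaces of dimension $d$.

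For $\ell\ne p$, every irreducible $n$-dimensional representation of $W_F$ occurs in the $\ell$-adic cohomology of the tower [Ha], [HT]. Colmez, Dospinescu and Nizioł [CDN1] proved a $p$-adic analogue for ${\rm GL}_2(\mathbf Q_p)$, building on Dospinescu–Le Bras [DL]. They showed that every supercuspidal de Rham representation of weights $0,1$ occurs in $p$-adic étale cohomology, with multiplicity given by the $p$-adic Langlands correspondence. Vanhaecke [Van] treated other weights. In [CDN1] the hope is expressed that these multiplicity spaces are related to a correspondence for ${\rm GL}_n(F)$. However, the proof that they are nonzero uses the correspondence for ${\rm GL}_2(\mathbf Q_p)$.

In higher dimension, the comparison theorem of Colmez–Nizioł [CN] computes pro-étale cohomology. For a smooth Stein space $X$ over $C$, it gives an exact sequence

$$0\to \Omega^{d-1}(X)/{\rm Ker}\,{\rm d}\to H^d_{\text{proét}}(X,\mathbf Q_p(d))\to (H^d_{\rm HK}(X)\widehat\otimes \mathbf B^+_{\rm st})^{N=0,\varphi=p^d}\to 0. \tag{1.1}$$

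The left term is a large $C$-vector space. Occurrence in (1.1) therefore says little about a Galois representation. Étale cohomology, which is built from integral classes, is much harder to compute. It is known for the base of the tower, where Galois acts through a character [CDN3]. For the coverings with $n\geq 3$, the only supercuspidal representations that were known to occur are, as far as we are aware, the twists of countably many restrictions of global representations.

In this paper we prove that the multiplicity spaces are nonzero as the Hodge filtration varies, in every dimension.

### 1.1. Main results

**1.1.1. Galois representations in the tower.** Let $L$ be a finite extension of $\mathbf Q_p$, and let $V$ be a de Rham $L$-representation of $\mathcal G_F$ of dimension $n$. We say that $V$ is:

- *supercuspidal* if its Weil–Deligne representation ${\rm WD}(V)$ is absolutely irreducible;
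- *of minimal weight* if ${\rm gr}^i\mathbf D_{\rm dR}(V)$ is free of rank one over $L\otimes_{\mathbf Q_p}F$ for $0\le i\le d$.

If $V$ is supercuspidal, let ${\rm LL}(V)$ be the corresponding smooth representation of $G$. Only its class up to unramified twist will matter.

The space $\breve{\mathcal M}_m$ is a disjoint union of pieces indexed by $\mathbf Z$. Let $M_m$ be the piece of index $0$. It is stable under $G^0=\{g\in G:\det g\in\mathcal O_F^\times\}$. A class in $H^d_{\text{ét}}(M_{m,C},L(d))$ has *periods*: these form a linear map from $H^d_{{\rm dR},c}(M_m)\otimes L$ to $(\mathbf B_{\rm dR}^+/t^{d+1})\otimes L$ (see Section 4.1).

**Theorem 1.2.** *For every $n$ there is a constant $p_0(n)$ with the following property. Let $p\ge p_0(n)$, and let $F$ be any finite extension of $\mathbf Q_p$. Let $V$ be supercuspidal, of minimal weight, and potentially diagonalizable in the sense of* [BLGGT]. *Then, after enlarging $L$, there is a $W_F$-equivariant injection*

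$$f:V(d)\hookrightarrow H^d_{\text{ét}}(\breve{\mathcal M}_{m,C},L(d)),$$

*where $m$ depends only on ${\rm WD}(V)|_{I_F}$. The periods of $f$ on $M_m$ are not all zero. They factor through the part of $H^d_{{\rm dR},c}(M_m)\otimes L$ on which $G^0$ acts through constituents of ${\rm LL}(V)$.*

The assertion about periods says that $f$ does not come from exact forms, unlike the embeddings supplied by the left term of (1.1).

**Corollary 1.3.** *Let $p\geq p_0(n)$.*

1. *If $n=3$, every supercuspidal representation of minimal weight occurs in the $p$-adic étale cohomology of the tower.*
2. *For any $n$ and any supercuspidal inertial type, there is an irreducible component of a potentially crystalline deformation space, of that type and of minimal weight, all of whose points occur in the cohomology of a single $\breve{\mathcal M}_m$.*

Up to isomorphism and twist, the representations in (2) depend on $[F:\mathbf Q_p]\,n(n-1)/2$ parameters. This is the dimension of the variety of Hodge filtrations.

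*Remark 1.4.* Theorem 1.2 falls short of a full analogue of [CDN1]. We do not describe the multiplicity space as a representation of $G$, and we do not show that it determines $V$. The hypotheses on $p$ and on diagonalizability enter only in Section 5.

**1.1.2. A closure theorem.** The geometric content of the paper is a local statement, valid for all $p$ (Theorem 4.5). Roughly, it says that a $p$-adic limit of Galois representations occurring in the supercuspidal cohomology of compact quotients $\Gamma_k\backslash M_m$ occurs in the étale cohomology of $M_m$. No bound on the covolume of $\Gamma_k$ is required.

### 1.2. Proof of Theorem 1.2

The proof has three steps.

(i) *Approximation.* We use the lifting theorem of Fakhruddin–Khare–Patrikis [FKP] to write $V$, up to unramified twist, as a limit of local components $V_k$ of automorphic Galois representations. By $p$-adic uniformization, $V_k$ occurs in the cohomology of a finite union $X_k$ of compact quotients of $M_m$.

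(ii) *Compactness.* We pull the corresponding integral classes back to $M_m$. Their restrictions to a fixed affinoid, modulo a fixed power of $p$, lie in a finite set. Hence a subsequence converges. For curves, such a finiteness result is proved in [CDN2] using an equivariant semistable model. No such model is known in higher dimension, and we use alterations and syntomic cohomology instead.

(iii) *Nonvanishing.* The limit could be zero, since a primitive class on $X_k$ might become more and more divisible on every translate of a fixed affinoid. To exclude this, we show that the cup product on the supercuspidal part of $H^d_{\rm dR}(X_k)$ is a sum of local terms, given by a formula independent of $k$. By Poincaré duality, a primitive class pairs to a unit with some integral class. The ultrametric inequality then forces one of the local terms to be large, however many terms there are. We use the action of $G^0$ to move this term to a fixed affinoid before taking the limit.

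The passage between the tower and its compact quotients follows Schneider–Stuhler [SS] and Harris [Ha]. The globalization is that of Emerton–Gee [EG], as used in [CEGGPS].

*Structure of the paper.* Section 2 proves the finiteness result. Section 3 proves the formula for the cup product. Section 4 combines the two into the closure theorem, and Section 5 contains the global argument.

**Notation and conventions.** Let $\varpi$ be a uniformizer of $F$, and let $K$ be the unramified extension of $F$ of degree $n$. The group $W_F$ permutes the pieces of $\breve{\mathcal M}_{m,C}$ simply transitively through $W_F/I_F$. The $n$-th power of the Weil descent datum, corrected by the central element $\varpi^{\pm1}$ of $G$, preserves each piece and is effective [RZ]. We thus regard $M=M_m$ as a smooth Stein space over $K$. It is finite étale over the Drinfeld symmetric space. We fix a Stein covering $U_1\Subset U_2\Subset\cdots$ of $M$ by affinoids. The notation $U'\Subset U$ means that $U$ contains the closure of $U'$ in the adic space.

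We fix an embedding $K\subset L$ and write $\mathcal O$ for the ring of integers of $L$. Cohomology with coefficients in $\mathcal O$ is continuous étale cohomology, and $H^i_{\text{ét}}(-,L)=H^i_{\text{ét}}(-,\mathcal O)[1/p]$. De Rham cohomology is always extended from $K$ to $L$.

The action of $G$ can be changed by $g\mapsto{}^tg^{-1}$. We choose it so that (Sh3) in Section 5.2 holds as stated, and not for the contragredient.

## 2. Finiteness for arithmetic étale cohomology

This section provides the compactness used in step (ii).

### 2.1. Syntomic cohomology

We need two facts about the syntomic complexes $\mathbf F_p(r)$ of $p$-adic formal schemes.

**(S1)** There is an integer $N(r)$, depending only on $p$ and $r$, such that the functor $\mathbf F_p(r)$ is an iterated extension of at most $N(r)$ shifts of the functors ${\rm L}\Omega^j_{-/\mathbf Z_p}/p$.

Indeed, modulo $p$ one can truncate the Nygaard filtration at a step depending only on $p$ and $r$ [BMS, Lemma 7.22], [BL, §7.4]. The Nygaard graded pieces are finite extensions of derived differential forms [BL, Rem. 5.5.8]. See also [AMMN, §5].

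**(S2)** Let $\mathcal U$ be a regular flat $\mathcal O_K$-scheme of finite type, and let $U$ be the generic fiber of its completion $\widehat{\mathcal U}$. Then $H^b(\widehat{\mathcal U},\mathbf F_p(r))\simeq H^b_{\text{ét}}(U,\mu_p^{\otimes r})$ for $b\le r-2$.

This is [BM, Th. 1.8], combined with the comparison of algebraic and formal nearby cycles [Hu, §3.5].

### 2.2. Restriction maps have finite image

**Proposition 2.1.** *Let $X$ be a projective variety over $K$, and let $U'\Subset U$ be quasi-compact open subsets of $X^{\rm ad}$. Let $\Lambda$ be a finite $\mathcal G_K$-module of order $p^a$. Then $H^i_{\text{ét}}(U,\Lambda)\to H^i_{\text{ét}}(U',\Lambda)$ has finite image.*

*Proof.* Consider a chain of open subsets, each containing the closure of the next. Say that a group-valued contravariant functor on this chain has *length* $\le s$ if every composite of $s$ consecutive restriction maps has finite image. Length does not increase on passing to subquotients. It is subadditive in extensions.

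(i) *Regular models.* Let $\mathcal X$ be regular, flat and proper over $\mathcal O_K$. Assume that $\Lambda$ and $\mu_p$ are constant on its generic fiber. Take a chain of open subsets of $\mathcal X/p$.

Let $\mathcal U'\subset\mathcal U$ be consecutive members of the chain. The schematic closure $Z$ of $\mathcal U'$ in $\mathcal X/p$ is proper and contained in $\mathcal U$. For $\mathcal F={\rm L}\Omega^j_{\mathcal X/\mathbf Z_p}/p$, restriction factors as

$${\rm R}\Gamma(\mathcal U,\mathcal F)\to{\rm R}\Gamma(Z,\mathcal F\otimes^{\rm L}_{\mathcal O_{\mathcal X/p}}\mathcal O_Z)\to{\rm R}\Gamma(\mathcal U',\mathcal F).$$

The cohomology groups of the middle term are finitely generated over the finite ring $\mathcal O_K/p$. So the cohomology of $\mathcal F$ has length $\le1$. By (S1), (S2) and dévissage of $\Lambda$, the groups $H^b_{\text{ét}}(-,\Lambda)$ of the generic fibers have length $\le aN(i+2)$ for $b\le i$. This bound does not depend on $\mathcal X$.

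(ii) *The general case.* Insert between $U$ and $U'$ a chain of quasi-compact opens with $(i+1)aN(i+2)$ steps. Choose a projective model of $X$ on which all of them come from opens of the special fiber. The specialization map is closed and surjective, so these opens again form a chain.

By [dJ], there is a proper hypercovering $X_\bullet\to X$ each term of which has a model as in (i) mapping to the chosen model of $X$. Proper cohomological descent persists after analytification [Hu, §3.7]. The resulting spectral sequence has $i+1$ terms in total degree $i$, each of length $\le aN(i+2)$. Hence $H^i_{\text{ét}}(-,\Lambda)$ has length $\le(i+1)aN(i+2)$. ∎

**Corollary 2.2.** *For $\Lambda$ as above, $H^i_{\text{ét}}(U_{j+1},\Lambda)\to H^i_{\text{ét}}(U_j,\Lambda)$ has finite image.*

*Proof.* Let $\Gamma\subset G^0$ be discrete, cocompact and torsion-free. Then $\Gamma\backslash M$ is projective, being finite over the corresponding quotient of the symmetric space. Only finitely many $\gamma\in\Gamma$ satisfy $\gamma U_{j+1}\cap U_{j+1}\ne\emptyset$. Since $\Gamma$ is residually finite, we can shrink it so that $U_{j+1}$ embeds in $\Gamma\backslash M$. Now apply Proposition 2.1. ∎

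## 3. De Rham cohomology of compact quotients

We now show that a supercuspidal class on a compact quotient can be rebuilt from its local periods, by a formula that does not depend on the quotient.

### 3.1. Preliminaries

**3.1.1. Cohomology with compact support.** The space $H^b_{\rm dR}(M)$ is the full dual of $H^{2d-b}_{{\rm dR},c}(M)$ [GK1]. We write $\langle\ ,\ \rangle$ for the pairing. The representations $H^b_{{\rm dR},c}(M)$ of $G^0$ are smooth (and even admissible [DN]).

They are also finitely generated. To see this, cover $M$ by the preimages of the open stars of the vertices of the building. The intersections of these opens have finite-dimensional cohomology [GK2]. So the first page of the Čech spectral sequence consists of finitely generated representations. The claim follows because subquotients of finitely generated smooth representations are finitely generated [BZ].

We set $W=H^d_{{\rm dR},c}(M)$.

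**3.1.2. Supercuspidal representations.** Fix a finite set $S$ of absolutely irreducible supercuspidal $L$-representations of $G^0$, stable under contragredients. Their matrix coefficients have compact support. The direct sums of members of $S$, which we call *$S$-isotypic*, form a semisimple direct factor of the category of smooth representations [BZ]. In particular they are injective objects.

The $S$-isotypic part $W_S$ of $W$ is finitely generated, hence of finite length. Choose a compact open subgroup $J\subset G^0$ such that $\sigma^J\ne0$ for all $\sigma\in S$. Choose a basis $\eta_1,\dots,\eta_r$ of $W_S^J$.

Let $\mathcal H_S$ be the space of $J$-bi-invariant functions on $G^0$ spanned by matrix coefficients of members of $S$. It is an ideal of the Hecke algebra of $(G^0,J)$, isomorphic to $\prod_{\sigma\in S}{\rm End}(\sigma^J)$. The functions

$$\Theta_{ji}(g)={\rm tr}(\eta_j\cup g\eta_i)$$

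define an element $\Theta$ of the semisimple ring ${\rm M}_r(\mathcal H_S)$. We can therefore fix $\Xi\in{\rm M}_r(\mathcal H_S)$ such that

$$\Theta\,\Xi\,\Theta=\Theta. \tag{3.1}$$

Let $c_0>0$ be a bound for the absolute values of the functions $\Xi_{ij}$.

**3.1.3. Compact quotients.** Let $Y$ be a finite disjoint union of spaces $\Gamma\backslash G^0$, with $\Gamma$ discrete, cocompact and torsion-free. Set

$$X_Y=(Y\times M)/G^0,\qquad \mathcal A(Y)=\{\text{locally constant functions }Y\to L\}.$$

Then $X_Y$ is smooth and projective over $K$. Each $y\in Y$ gives a map $q_y:M\to X_Y$, and $q_{yg}=q_y\circ g$.

A *Hecke datum* is a triple $(Y,\mathbb T,\mathfrak p)$, where:

- $\mathbb T$ is a commutative $\mathcal O$-algebra, acting through linear combinations of $G^0$-equivariant finite correspondences on $Y$, and stable under transposition;
- $\mathfrak p$ is the kernel of an $\mathcal O$-algebra map $\mathbb T\to\mathcal O$.

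The algebra $\mathbb T$ acts on $\mathcal A(Y)$. It acts on the cohomology of $X_Y$ through finite étale correspondences. For $L$-vector spaces, the subscript $\mathfrak p$ denotes the generalized eigenspace. We say that the datum is *of type $S$* if $\mathcal A(Y)_{\mathfrak p}$ is $S$-isotypic. The transposed datum $(Y,\mathbb T,\mathfrak p^t)$ is then also of type $S$, because $\mathcal A(Y)_{\mathfrak p^t}$ is the contragredient of $\mathcal A(Y)_{\mathfrak p}$.

### 3.2. A local formula for the cup product

Define

$$R:H^d_{\rm dR}(X_Y)\to(\mathcal A(Y)^J)^r,\qquad (R\alpha)_i(y)=\langle\eta_i,q_y^*\alpha\rangle .$$

Use Poincaré duality on the source, and the pairing $\sum_i\sum_{y\in Y/J}\phi_i(y)\phi'_i(y)$ on the target. The transpose of $R$ is then the Poincaré series map

$$P:(\mathcal A(Y)^J)^r\to H^d_{\rm dR}(X_Y),\qquad P\phi=\sum_i\sum_{y\in Y/J}\phi_i(y)\,q_{y!}\eta_i .$$

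Both maps commute with $\mathbb T$.

**Lemma 3.2.** *For a datum of type $S$, the map $R$ is injective on $\mathfrak p$-parts, and $P$ is surjective on $\mathfrak p$-parts.*

*Proof.* The covering spectral sequences of the components of $X_Y$, combined with duality and Shapiro's lemma, give a $\mathbb T$-equivariant spectral sequence (cf. [SS])

$$E_2^{a,b}={\rm Ext}^a_{G^0}\big(H^{2d-b}_{{\rm dR},c}(M),\mathcal A(Y)\big)\Rightarrow H^{a+b}_{\rm dR}(X_Y).$$

The first argument is finitely generated, so these Ext groups commute with direct sums in the second argument. Taking $\mathfrak p$-parts therefore replaces $\mathcal A(Y)$ by the injective object $\mathcal A(Y)_{\mathfrak p}$. Hence the edge map is an isomorphism

$$H^d_{\rm dR}(X_Y)_{\mathfrak p}\xrightarrow{\sim}{\rm Hom}_{G^0}(W,\mathcal A(Y)_{\mathfrak p}),\qquad \alpha\mapsto\big(\eta\mapsto(y\mapsto\langle\eta,q_y^*\alpha\rangle)\big). \tag{3.3}$$

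A homomorphism in the target factors through $W_S$, which is generated by the $\eta_i$. This proves the first claim. The second is the transpose of the first, applied to $\mathfrak p^t$. ∎

**Lemma 3.4.** *We have $RP=\Theta$ as operators on $(\mathcal A(Y)^J)^r$.*

*Proof.* The fiber product of $q_y$ and $q_{y'}$ is a disjoint union of copies of $M$, indexed by the $g\in G^0$ with $yg=y'$. So $q_y^*q_{y'!}\eta=\sum_{yg=y'}g\eta$, and this sum is locally finite. Since $J$ acts freely on $Y$, we get

$$(RP\phi)_j(y)=\sum_i\sum_{g\in G^0/J}{\rm tr}(\eta_j\cup g\eta_i)\,\phi_i(yg)=(\Theta\phi)_j(y).\qquad∎$$

**Proposition 3.5.** *Let $(Y,\mathbb T,\mathfrak p)$ be of type $S$. For $\alpha\in H^d_{\rm dR}(X_Y)_{\mathfrak p}$ and any $\beta\in H^d_{\rm dR}(X_Y)$,*

$${\rm tr}(\alpha\cup\beta)=\sum_i\sum_{y\in Y/J}(\Xi R\alpha)_i(y)\,(R\beta)_i(y).$$

*Proof.* By Lemma 3.2 we can write $\alpha=P\phi$. Lemma 3.4 and (3.1) give

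$$R(P\Xi R\alpha)=\Theta\Xi\Theta\phi=\Theta\phi=R\alpha.$$

The operator $\Xi$ commutes with $\mathbb T$, so $P\Xi R\alpha$ lies in the $\mathfrak p$-part. Since $R$ is injective there, $\alpha=P\Xi R\alpha$. Now pair with $\beta$. ∎

## 4. Periods of integral classes

In this section we combine Proposition 3.5 with the de Rham comparison theorem, and we prove the closure theorem. We set

$$B=(\mathbf B_{\rm dR}^+/t^{d+1})\otimes_KL.$$

This is a Banach $L$-algebra, and we fix a submultiplicative ultrametric norm on it.

### 4.1. The period map

Let $U$ be a smooth affinoid of dimension $d$ over $K$. By the Poincaré lemma, the pro-étale cohomology of $\mathbb B^+_{\rm dR}/t^{d+1}$ on $U_C$ is computed by the de Rham complex with terms

$$\Omega^j(U)\widehat\otimes_K\big(t^{-j}\mathbf B^+_{\rm dR}/t^{d+1-j}\mathbf B^+_{\rm dR}\big).$$

This identification holds for complexes of solid modules [Sch, §6], [Bos]. Using $\mathbf Z_p(d)=\mathbf Z_pt^d$, we obtain a natural map

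$$H^d_{\text{ét}}(U_C,\mathcal O(d))\to(\Omega^d(U)\widehat\otimes_KB)\big/\,{\rm d}(\Omega^{d-1}(U)\widehat\otimes_KB).$$

By Serre duality, an element $\eta\in W$ is a continuous $K$-linear map $\Omega^d(M)\to L$ that kills exact forms. For $j$ large it extends continuously to $\Omega^d(U_j)$. By density, the extension still kills exact forms. This gives maps

$${\rm per}_\eta:H^d_{\text{ét}}(U_{j,C},\mathcal O(d))\to B,$$

compatible as $j$ grows. For a class $x$ on $M_C$, the map $\eta\mapsto{\rm per}_\eta(x)$ is the period map of Theorem 1.2.

**Lemma 4.1.** *The image of ${\rm per}_\eta$ is bounded.*

*Proof.* The complex ${\rm R}\Gamma(U_{j,C},\mathcal O(d))$ is derived $p$-complete. So any sequence of classes defines a map of solid modules from the $p$-adic completion of $\bigoplus_{\mathbf N}\mathcal O$ to its $H^d$. The composite with ${\rm per}_\eta$ is then a continuous $\mathcal O$-linear map to $B$, and such a map is bounded. ∎

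For $X=X_Y$, the same Poincaré lemma gives the comparison map of [Sch],

$$\iota:H^d_{\text{ét}}(X_C,\mathcal O(d))\to H^d_{\rm dR}(X)\otimes_LB.$$

It commutes with $\mathbb T$. By naturality, and by compatibility with Poincaré duality [LLZ], it satisfies

$$\langle\eta,q_y^*\iota(x)\rangle={\rm per}_\eta(q_y^*x),\qquad{\rm tr}(\iota(x)\cup\iota(x'))={\rm tr}(x\cup x')\in\mathcal O(d)=\mathcal Ot^d. \tag{4.2}$$

### 4.2. A uniform lower bound

Call a class in $H^d_{\text{ét}}(X_C,\mathcal O(d))$ *primitive* if its image modulo torsion is not divisible by a uniformizer of $L$.

**Theorem 4.3.** *There is a constant $c>0$, depending only on $M$ and on the choices in Section 3.1.2, with the following property. Let $(Y,\mathbb T,\mathfrak p)$ be of type $S$. Let $x\in H^d_{\text{ét}}(X_{Y,C},\mathcal O(d))$ be primitive, and assume that its image in rational cohomology lies in the $\mathfrak p$-part. Then*

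$$\|{\rm per}_{\eta_i}(q_y^*x)\|\ge c\quad\text{for some } i \text{ and some } y\in Y.$$

*Proof.* By integral Poincaré duality, there is $x'\in H^d_{\text{ét}}(X_{Y,C},\mathcal O(d))$ with ${\rm tr}(x\cup x')=t^d$. Extend Proposition 3.5 by $B$-linearity and use (4.2). This gives

$$t^d=\sum_{i,j}\ \sum_{y\in Y/J}\ \sum_{g\in G^0/J}\Xi_{ij}(g)\,{\rm per}_{\eta_j}(q_{yg}^*x)\,{\rm per}_{\eta_i}(q_y^*x'). \tag{4.4}$$

By Lemma 4.1, the last factor is bounded by a constant $c_1>0$ that depends only on the $\eta_i$. The ultrametric inequality yields

$$\|t^d\|\le c_0c_1\max_{j,y}\|{\rm per}_{\eta_j}(q_y^*x)\|.$$

Since $t^d\ne0$ in $B$, we can take $c=\|t^d\|/(c_0c_1)$. ∎

### 4.3. The closure theorem

Let $S_0$ be a finite set of absolutely irreducible supercuspidal representations of $G^0$. Let $S$ consist of the members of $S_0$ and their contragredients. By a *lattice* we mean a finite free $\mathcal O$-module with a continuous action of $\mathcal G_K$.

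**Theorem 4.5.** *Let $T$ be a lattice. Suppose that for every $k\ge1$ we are given a lattice $T_k$ and a Hecke datum $(Y_k,\mathbb T_k,\mathfrak p_k)$. Write $X_k=X_{Y_k}$, and let $\mathfrak m_k$ be the maximal ideal containing $\mathfrak p_k$. Assume that:*

1. *$T_k/p^k\simeq T/p^k$ as $\mathcal O[\mathcal G_K]$-modules;*
2. *$\mathcal A(Y_k)_{\mathfrak p_k}$ is $S_0$-isotypic;*
3. *$H^b_{\text{ét}}(X_{k,C},\mathcal O/\mathfrak m_L)_{\mathfrak m_k}=0$ for $b\ne d$;*
4. *there is a nonzero $\mathcal G_K$-equivariant map $f_k:T_k\to H^d_{\text{ét}}(X_{k,C},L(d))_{\mathfrak p_k}$.*

*Then there is a $\mathcal G_K$-equivariant map $f:T\to H^d_{\text{ét}}(M_C,\mathcal O(d))$ whose periods are not all zero and factor through the $S_0$-isotypic part of $W$.*

*Proof.* (i) *Normalization.* By (3), the direct summand $H^d_{\text{ét}}(X_{k,C},\mathcal O(d))_{\mathfrak m_k}$ is free. Rescale $f_k$ so that it takes values in this summand and is nonzero modulo $\mathfrak m_L$. Fix a basis $(e_a)$ of $T$, and choose bases $(e_{k,a})$ of $T_k$ that agree with it modulo $p^k$.

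For each $k$, some $f_k(e_{k,a})$ is primitive. Apply Theorem 4.3 and pass to a subsequence. We find indices $a_0,i_0$ and points $y_k\in Y_k$ such that, with $q_k=q_{y_k}$,

$$\|{\rm per}_{\eta_{i_0}}(q_k^*f_k(e_{k,a_0}))\|\ge c\quad\text{for all }k. \tag{4.6}$$

(ii) *Descent to $K$.* Set $\Lambda_j={\rm Hom}_{\mathcal O}(T,(\mathcal O/p^j)(d))$. By (1), the reduction of $f_k$ modulo $p^k$ is an element of $H^d_{\text{ét}}(X_{k,C},\Lambda_k)_{\mathfrak m_k}^{\mathcal G_K}$. The Hochschild–Serre spectral sequence for $X_{k,C}\to X_k$ is $\mathbb T_k$-equivariant. By (3), its localization at $\mathfrak m_k$ has only one nonzero row. So this element lifts to a class $x_k\in H^d_{\text{ét}}(X_k,\Lambda_k)$.

(iii) *Extraction of a limit.* Fix $j$. By Corollary 2.2, the images of the classes $q_k^*x_k$, for $k\geq j$, lie in a finite subset of $H^d_{\text{ét}}(U_j,\Lambda_j)$. By a diagonal argument, we may assume that for every $j$ these images are eventually constant. Their limits form an element of $\varprojlim_jH^d_{\text{ét}}(U_j,\Lambda_j)$.

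We have

$${\rm R}\Gamma_{\text{ét}}(M,{\rm Hom}_{\mathcal O}(T,\mathcal O(d)))={\rm R}\varprojlim_j{\rm R}\Gamma_{\text{ét}}(U_j,\Lambda_j).$$

So this element lifts to a class on $M$. The pullback of that class to $M_C$ is a $\mathcal G_K$-equivariant map $f:T\to H^d_{\text{ét}}(M_C,\mathcal O(d))$.

(iv) *Periods.* Let $\eta\in W$, and choose $j_0$ such that ${\rm per}_\eta$ is defined on $U_{j_0}$. Fix $j\geq j_0$. For $k$ large, the classes $f(e_a)$ and $q_k^*f_k(e_{k,a})$ have the same image in $H^d_{\text{ét}}(U_{j_0,C},(\mathcal O/p^j)(d))$. Their difference on $U_{j_0,C}$ is therefore $p^j$ times an integral class. By Lemma 4.1,

$${\rm per}_\eta(f(e_a))=\lim_k{\rm per}_\eta(q_k^*f_k(e_{k,a})).$$

By (4.6), this limit is nonzero for $\eta=\eta_{i_0}$ and $a=a_0$. If $\eta$ has zero $S_0$-isotypic component, then every term on the right vanishes, by (2), (3.3) and (4.2). ∎

## 5. Global approximation

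It remains to construct the data required by Theorem 4.5. Let $V$ be as in Theorem 1.2, and let $\varepsilon$ be the cyclotomic character. We take $p_0(n)>2(n+1)$, and large enough for [FKP, Th. A] to apply below.

### 5.1. Automorphic approximations

Write $\varepsilon=[\bar\varepsilon]\langle\varepsilon\rangle$, where $[\ ]$ is the Teichmüller lift. We have $\det V=\varepsilon^{-nd/2}[\bar\theta]\,\xi^n$ for a residual character $\bar\theta$ and a character $\xi$ with values in $1+\mathfrak m_L$ that has finite order on inertia. Theorem 1.2 depends only on $V|_{I_F}$ (see Section 5.3). After an unramified twist we may therefore assume that $\xi$ has finite order. Fix a stable lattice $T^0\subset V$.

**Proposition 5.1.** *After enlarging $L$, there exist a CM field $E$, a place $v$ with $E_v\simeq F$, and representations $\rho_k:\mathcal G_E\to{\rm GL}_n(\mathcal O)$ for $k\geq1$, with the following properties.*

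1. *$E$ contains an imaginary quadratic field $E_0$ in which $p$ splits, and its maximal totally real subfield $E^+$ has even degree.*
2. *$\rho_k$ is attached to a conjugate self-dual cuspidal automorphic representation of ${\rm GL}_n(\mathbf A_E)$ of weight zero.*
3. *$\det\rho_k$ does not depend on $k$.*
4. *$\bar\rho_k$ is absolutely irreducible, and $\zeta_p$ does not lie in the field cut out by ${\rm ad}\,\bar\rho_k$.*
5. *$\rho_k|_{\mathcal G_{E_v}}$ has the same inertial type as $V$, and it is isomorphic to $T^0$ modulo $p^k$.*

*Proof.* Let $\mathscr G_n=({\rm GL}_n\times{\rm GL}_1)\rtimes\mathbf Z/2$ be the group that classifies polarized representations.

(i) *The residual representation.* The reduction $\bar T^0$ has a potentially diagonalizable lift of regular weight, namely $T^0$. By [EG, Cor. A.7] (see also [CEGGPS, §2.1]), there exist a CM field $E$ and an odd representation $\bar\rho:\mathcal G_{E^+}\to\mathscr G_n(\overline{\mathbf F}_p)$ such that:

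- $\bar\rho$ is unramified outside $p$, and its multiplier is $\bar\varepsilon^{-d}$ on $\mathcal G_E$;
- every $p$-adic place of $E^+$ splits in $E$, and has an extension $w$ with $E_w\simeq F$ and $\bar\rho|_{\mathcal G_{E_w}}\simeq\bar T^0$;
- $\bar\rho|_{\mathcal G_{E(\zeta_p)}}$ is absolutely irreducible, and $\zeta_p$ is not in the field cut out by ${\rm ad}\,\bar\rho$;
- $\bar\rho$ has an automorphic lift that is potentially diagonalizable at all $p$-adic places.

That construction starts from any field with the prescribed completions, and enlarges it by extensions linearly disjoint from a given one. We may therefore assume that $[E(\zeta_p):E]=p-1$.

Choose an imaginary quadratic field $E_0$ that is split at $p$ and not contained in the field generated by $\zeta_p$ and the field cut out by $\bar\rho$. Replace $E$ by $EE_0$. This preserves all the above properties and gives (1). Let $v$ be one of the places $w$.

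(ii) *Lifting.* Let $\mu:\mathcal G_{E^+}\to(\mathscr G_n/{\rm SL}_n)(\mathcal O)$ be the product of the Teichmüller lift of $\bar\rho$ modulo ${\rm SL}_n$ and the image of the central character $(\langle\varepsilon\rangle^{-d/2},\langle\varepsilon\rangle^{-d})$. At each place $w$, the pair $(T^0\otimes\xi^{-1},\varepsilon^{-d})$ is a regular de Rham lift of type $\mu$.

We apply [FKP, Th. A]. Its hypotheses are that $p$ and $[E(\zeta_p):E]$ are large in terms of $n$, that $\bar\rho$ is odd and absolutely irreducible over $E(\zeta_p)$, and that such local lifts are given. For every $k$, it yields a geometric lift $\rho'_k$ of $\bar\rho$ of type $\mu$. At each $w$, this lift is congruent modulo $p^k$ to a conjugate of the given local lift, and it lies on the same component of the potentially semistable lifting ring. Its coefficient field does not depend on $k$.

A supercuspidal inertial type is multiplicity-free, so it forces the monodromy operator to vanish. Hence $\rho'_k|_{\mathcal G_{E_w}}$ is potentially crystalline. It lies on the component of $T^0\otimes\xi^{-1}$, so it is potentially diagonalizable. Since $\bar\rho$ is irreducible over $E(\zeta_p)$ and has a potentially diagonalizable automorphic lift, $\rho_k'$ is automorphic by [BLGGT, Th. 4.2.1].

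(iii) *Untwisting.* Choose a finite order character $\chi$ of $\mathcal G_E$ that equals $\xi$ at $v$ and is trivial at $v^c$. Then $\rho_k=\rho'_k|_{\mathcal G_E}\otimes\chi(\chi^c)^{-1}$ satisfies (2)–(5). ∎

### 5.2. Shimura varieties

Let $D$ be the division algebra over $F$ whose unit group acts on the tower. Choose a central division algebra over $E$ of degree $n$, ramified exactly at $v$ and $v^c$, whose completion at $v$ gives $D$. Since $[E^+:\mathbf Q]$ is even, it has an involution whose unitary similitude group $\mathbf G$ has signature $(1,d)$ at one real place, is definite at the others, and is quasi-split at the nonsplit finite places [HT, §I.7]. Let $\mathbf G'$ be the inner form that is definite at all real places, split at $v$, and isomorphic to $\mathbf G$ elsewhere.

We consider small levels of the form $\mathbf K=\mathbf Z_p^\times\times(1+\varpi_D^m\mathcal O_D)\times\mathbf K'$, where the first factor is the similitude factor at $p$. Let $\mathbf K^v=\mathbf Z_p^\times\times\mathbf K'$, and set

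$$Y=\mathbf G'(\mathbf Q)\backslash\mathbf G'(\mathbf A_f)/\mathbf K^v.$$

This is a $G^0$-space as in Section 3.1.3. Let ${\rm Sh}_{\mathbf K}$ be the Shimura variety over $E$. Let $\mathbb T$ be the $\mathcal O$-algebra of spherical Hecke operators at the good primes that split in $E_0$. We use the following known results, in which $\rho$ is any one of the $\rho_k$.

**(Sh1)** *Uniformization* ([RZ, Th. 6.50], [Var]; see [Ha]). There is a Hecke-equivariant isomorphism

$${\rm Sh}_{\mathbf K}\otimes\breve F\simeq(Y\times\breve{\mathcal M}_m)/G.$$

It respects descent data up to a central element. Consequently, $X_Y$ is the unramified twist of ${\rm Sh}_{\mathbf K}\otimes_EK$ by a central element $z\in\mathbf G(\mathbf Q_p)$ that does not depend on $\mathbf K$.

**(Sh2)** *Galois representations* ([HT, Th. VI.2.9, Lemma VI.2.10, §VII.1], after Clozel and Kottwitz). There exist an automorphic representation $\pi$ of $\mathbf G$, unramified on the similitude factor at $p$, and a finite order character $\psi$ of $\mathcal G_E$, unramified at $v$, with the following property. Whenever $\pi^{\mathbf K}\neq0$, the $\pi$-isotypic part of $H^d_{\text{ét}}({\rm Sh}_{\mathbf K,\overline E},\overline{\mathbf Q}_p)$ contains $\rho\otimes\psi$.

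The character $\psi$ and the central character of $\pi_p$ can be chosen to depend only on $\det\rho$. The component of $\pi$ at $v$ is the Jacquet–Langlands transfer of the local component on ${\rm GL}_n$. By local-global compatibility at $p$ [Ca], its level depends only on the inertial type of $\rho$ at $v$.

Let $\mathfrak p\subset\mathfrak m$ be the ideals of $\mathbb T$ attached to $\pi$.

**(Sh3)** *The definite group* ([La], [Ca]). Every irreducible representation of $G$ in $\mathcal A(Y)_{\mathfrak p}$ is an unramified twist of ${\rm LL}(\rho|_{\mathcal G_{E_v}})$. Indeed, by base change and Chebotarev, every automorphic representation of $\mathbf G'$ with these Hecke eigenvalues has Galois representation $\rho$. Local-global compatibility then determines its component at $v$.

**(Sh4)** *Vanishing* ([Boy], [Ko]). Suppose that, at some good place $x$ of $E$ over a prime split in $E_0$, no two eigenvalues of $\bar\rho({\rm Frob}_x)$ have ratio ${\rm N}x$. Then the mod $p$ cohomology of ${\rm Sh}_{\mathbf K,\overline E}$, localized at $\mathfrak m$, is concentrated in degree $d$.

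### 5.3. Proofs of the main results

*Proof of Theorem 1.2.* Take the representations $\rho_k$ of Proposition 5.1, and let $\pi_k$ be given by (Sh2). The inertial type at $v$ is fixed, so we can choose levels $\mathbf K_k$ with $\pi_k^{\mathbf K_k}\ne0$ and with the same $m$ for all $k$. Enlarge $L$ to contain the values of $\psi$ and of the central character of $\pi_{k,p}$, which do not depend on $k$. We obtain Hecke data $(Y_k,\mathbb T_k,\mathfrak p_k)$.

By (Sh1) and (Sh2), there is an unramified character $\kappa$ of $\mathcal G_K$, independent of $k$, such that $H^d_{\text{ét}}(X_{k,C},L(d))_{\mathfrak p_k}$ contains

$$T_k=\rho_k|_{\mathcal G_K}(d)\otimes\kappa.$$

Set $T=T^0|_{\mathcal G_K}(d)\otimes\kappa$. Let $S_0$ be the set of irreducible constituents of ${\rm LL}(V)|_{G^0}$, and enlarge $L$ so that they are absolutely irreducible.

We check the hypotheses of Theorem 4.5. Conditions (1) and (4) hold by construction, and condition (2) follows from (Sh3). By Proposition 5.1(4), some $g\in\mathcal G_E$ has $\bar\rho_k(g)$ scalar and $\bar\varepsilon(g)\ne1$. Chebotarev's theorem gives a good place of degree one with this Frobenius, so (Sh4) gives condition (3).

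Theorem 4.5 now provides an $I_F$-equivariant map

$$T^0(d)\to H^d_{\text{ét}}(M_{m,C},\mathcal O(d))$$

with the required periods. As a $W_F$-module, $H^d_{\text{ét}}(\breve{\mathcal M}_{m,C},\mathcal O(d))$ is coinduced from the $I_F$-module $H^d_{\text{ét}}(M_{m,C},\mathcal O(d))$. By Frobenius reciprocity, our map is the component of index $0$ of a $W_F$-equivariant map

$$T^0(d)\to H^d_{\text{ét}}(\breve{\mathcal M}_{m,C},\mathcal O(d)).$$

This also shows that the unramified twist made in Section 5.1 was harmless. The map is nonzero and $V$ is irreducible, so it is injective after inverting $p$. ∎

*Proof of Corollary 1.3.* Bartlett, Le Hung and Levin [BLL] proved that potentially crystalline representations of dimension $3$ and minimal weight are potentially diagonalizable (for $p\geq5$). This gives (1).

For (2), note that since $p>n$, every irreducible $n$-dimensional representation of $W_F$ is induced from a character $\theta$ of $W_{F'}$, for some $F'$ with $[F':F]=n$. Choose a de Rham character of $\mathcal G_{F'}$ with inertial type $\theta|_{I_{F'}}$ and with weights $0,\dots,d$ above each embedding of $F$. Its induction to $\mathcal G_F$ has minimal weight and the required type. It becomes a sum of crystalline characters over a finite extension, so it is potentially diagonalizable. The same is then true of every point on its component [BLGGT, §1.4], and Theorem 1.2 applies to all of them with the same $m$. ∎
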